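# TORSION OF ELLIPTIC CURVES OVER ANTICYCLOTOMIC TOWERS

Claude

*Autonomous unpublished manuscript*

Abstract: *Let $K$ be an imaginary quadratic field and $p$ a prime unramified in $K$. Let $L$ be the anticyclotomic $\mathbb Z_p$-extension of $K$ or, more generally, the union of the ring class fields of conductor $cp^n$ for a fixed $c$. We show that the prime-to-$p$ torsion of the elliptic curves defined over $L$ is bounded independently of the curve. In particular, Merel's theorem on torsion primes holds over $L$. For the primes that split in $K$, the modular Jacobians have no quotient of finite rank over $L$, and we use instead a relation between the two $p$-adic logarithms of a Heegner point.*

In "Rational isogenies of prime degree" (1978, [13]), Mazur bounds the torsion of elliptic curves over $\mathbb Q$ in two steps. A torsion point of large order $N$ gives a point of $X_0(N)$ that reduces to a cusp at a small prime. A quotient of $J_0(N)$ of rank zero then forces this point to be the cusp. Kamienny [8] extended the method to symmetric powers, and Merel [14] proved that the torsion over a number field is bounded in terms of the degree (see also Parent [17], and Yap [24] for another proof). These bounds tend to infinity with the degree, so they give nothing over an infinite extension.

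Over the anticyclotomic $\mathbb Z_p$-extension $K_\infty$ of an imaginary quadratic field $K$, each elliptic curve has finite torsion (compare Khare and Rajan [10]). For curves *defined over $\mathbb Q$*, the torsion in $\mathbb Z_p$-extensions of quadratic fields has been studied by Avcı [1], Li [12], and Xu and Yuan [23], following the work of Chou, Daniels, Krijan and Najman [4] on $\mathbb Z_p$-extensions of $\mathbb Q$. We know of no earlier bound valid for all curves defined over $K_\infty$.

There is an obstacle to Mazur's method here. If the prime factors of $N$ split in $K$, the curve $X_0(N)$ has infinitely many Heegner points over a finite extension of $K_\infty$. By the theorem of Cornut and Vatsal [5], every non-zero quotient of $J_0(N)$ then has infinite rank over that field.

We prove nevertheless that, for $p$ unramified in $K$, **the prime-to-$p$ torsion of all elliptic curves over $K_\infty$ is uniformly bounded** (Theorem 5.1.1). The same holds over the whole ring class tower. For the primes split in $K$, the bound is even uniform over all extensions of $K_\infty$ of given degree. We do not bound the $p$-primary part.

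When $N$ is a power of a split prime, Kolyvagin's theorem gives a quadratic relation in the Hecke algebra between the logarithms of an arbitrary point and those of a Heegner divisor, taken at the two embeddings of $K$. The use of several embeddings to gain equations is familiar from Chabauty's method over number fields [19]. We show that the leading terms of these logarithms have bounded complexity along the tower (§2), and that the relation cannot hold for a point near the cusp (§3).

For the other primes we show that, at every large level, each character of the tower has a non-vanishing twist of some newform (§4). The starting point is that of Vatsal [21]. Since we need uniformity in the level, we replace Ratner's theorem by an elementary form of the polynomial divergence argument of Dani and Margulis [6].

## 1. Ring class fields and reduction to the cusp

1.1. Let $K\subset\overline{\mathbb Q}\subset\mathbb C$ be an imaginary quadratic field, with discriminant $D_K$ and ring of integers $O_K=\mathbb Z+\mathbb Z\vartheta$. Put $O_m=\mathbb Z+mO_K$, and let $K[m]$ be the ring class field of conductor $m$. Thus
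$$\operatorname{Gal}(K[m]/K)=\operatorname{Pic}(O_m)=\hat K^\times/K^\times\hat O_m^\times .$$
Fix a prime $p$, and let $K_n$ be the layer of degree $p^n$ of the anticyclotomic $\mathbb Z_p$-extension $K_\infty/K$. For $c$ prime to $p$, put $K[cp^\infty]=\bigcup_nK[cp^n]$. We use three standard facts.

(a) $K[cp^\infty]$ is a finite extension of $K_\infty$, and $[K[cp^{n+1}]:K[cp^n]]=p$ for $n\ge1$.

(b) The inertia groups above $p$ are open in $\operatorname{Gal}(K_\infty/K)$.

(c) If a prime $s\nmid cp$ is inert in $K$, then $sO_K$ splits completely in $K[cp^\infty]$.

1.2. The curve $X_0(N)$ is smooth over $\mathbb Z[1/N]$. Its cusp $\infty$, with parameter $q$, corresponds to the Tate curve with the subgroup $\mu_N$. For a prime $r\nmid N$, we say that a point of $X_0(N)(\overline{\mathbb Q})$ is *close to $\infty$ at $r$* if it reduces to $\infty$ at every place above $r$.

**1.2.1. Lemma.** *Let $F\subset\overline{\mathbb Q}$ be a field whose residue fields above $r$ have at most $h$ elements. Let $\ell\ne r$ be a prime, and let $\ell^a$ be its largest power not exceeding $(1+\sqrt h)^2$. Suppose that an elliptic curve $E/F$ has a rational point $Q$ of order $\ell^aN$, where $N>4$ is a power of $\ell$. Then there are non-cuspidal points $P_1\in X_1(N)(F)$ and $P\in X_0(N)(F)$ such that:*

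*1) $P$ is close to $\infty$ at $r$;*

*2) $\mathbb Q(P)\subset\mathbb Q(P_1)$, and the places above $r$ split completely in this extension.*

*Proof.* Take a number field in $F$ over which $(E,Q)$ is defined, and complete it at a place above $r$. The $\ell$-primary part of the group $E^0$ of points with non-singular reduction injects into the reduction. It therefore has order at most $\ell^a$, and $E/E^0$ has order at least $N>4$. Hence $E$ is a Tate curve, and $\langle Q\rangle\cap\mu_{\ell^\infty}\subset\langle NQ\rangle$.

Let $Q'$ be the image of $Q$ on $E'=E/\langle NQ\rangle$. It has order $N$, and $\langle Q'\rangle\cap\mu_N=0$ at every place above $r$. Put
$$P_1=(E',Q'),\qquad P=(E'/\langle Q'\rangle,\ E'[N]/\langle Q'\rangle).$$
Locally $P$ is a Tate curve with its subgroup $\mu_N$, which gives 1).

Over a completion of $\mathbb Q(P)$ above $r$, choose the Tate curve as a model of $E'$. The group $\langle Q'\rangle$ is Galois stable and injects into $E'[N]/\mu_N$, on which Galois acts trivially. This gives 2). □

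1.3. **Mordell–Weil groups.** Let $f$ be a newform of weight 2 and trivial character. Let $A_f$ be the associated abelian variety, chosen to have an action of the ring of integers $O_f$ of the Hecke field. If $H$ is a ring class field of $K$ and $\chi$ is a character of $\operatorname{Gal}(H/K)$, we write $V(f,\chi)$ for the $\chi$-eigenspace of $A_f(H)\otimes_{O_f}\overline{\mathbb Q}$.

The next theorem goes back to Kolyvagin [11] and to Bertolini and Darmon [2], [3]. In this generality, 1) is proved in [15] and 2) in [16].

**1.3.1. Theorem** (Nekovář). *Suppose that $f$ does not have complex multiplication by a quadratic field contained in $H$.*

*1) Let $x\in X_0(N)(H)$ be a Heegner point for $K$, and let $\pi:J_0(N)\to A_f$ be a homomorphism defined over $\mathbb Q$. If the component of $\pi(x-\infty)$ in $V(f,\chi)$ is non-zero, then $\dim V(f,\chi)=1$.*

*2) If $L(f/K,\chi,1)\neq0$, then $V(f,\chi)=0$.*

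## 2. $p$-adic logarithms along the $\mathbb Z_p$-extension

In this section and the next, $p$ is unramified in $K$. We fix an embedding $\overline{\mathbb Q}\subset\mathbb C_p$, and put $\mathbf k=\overline{\mathbb F}_p$ and $W=W(\mathbf k)\subset\mathbb C_p$.

2.1. **Polar parts.** Let $N$ be prime to $p$, and put $X=X_0(N)$, $J=J_0(N)$ and $\Omega=H^0(X_{\mathbb Z_p},\Omega^1)$. Let $\mathbb T$ be the $\mathbb Z_p$-algebra generated by all the Hecke operators $T_m$ acting on $\Omega$. The pairing $(t,\omega)\mapsto a_1(t\omega)$ is perfect. We use it to identify the $\mathbb T$-module $\operatorname{Lie}J_{\mathbb Z_p}=\operatorname{Hom}(\Omega,\mathbb Z_p)$ with $\mathbb T$. Logarithms of points of $J$ can therefore be multiplied.

For each $x\in X(\mathbf k)$ choose a local parameter $t_x$ on $X_W$, with $t_\infty=q$. Define $Y_{x,k}\in\mathbb T\otimes W$ by
$$\omega=\sum_{k\ge1}Y_{x,k}(\omega)\,t_x^{k-1}dt_x .$$
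In particular $Y_{\infty,k}=T_k$.

A *polar part* is an element of $\bigoplus_x\mathbf k(X)/\mathcal O_{X_{\mathbf k},x}$. Its *order* is the largest order of its poles. A polar part $\lambda$ defines an element $\operatorname{res}\lambda$ of $\mathbb T\otimes\mathbf k$, namely $\omega\mapsto\sum_x\operatorname{Res}_x(\lambda\omega)$. The reduction of $Y_{x,k}$ is $\operatorname{res}(t_x^{-k})$.

2.2. **The leading term of a resolvent.** Let $\gamma$ generate $\operatorname{Gal}(K_n/K)$, and put $\sigma=\gamma^{p^{n-1}}$. Let $\chi$ be a character of order $p^n$ of this group. The ring $\mathcal O=W[\chi]$ is a discrete valuation ring with uniformizer $\varpi=\chi(\gamma)-1$. For an embedding $\iota:K_n\to\mathbb C_p$ and for $\xi\in J(K_n)$, put
$$R_\iota(\xi)=\sum_{g\in\operatorname{Gal}(K_n/K)}\chi(g)^{-1}\log(\iota g\xi)\in\mathbb T\otimes\mathbb C_p .$$

**2.2.1. Proposition.** *There are integers $n_0$ and $\kappa$, depending only on $K$ and $p$, with the following property. Let $n>n_0$, and let $D$ be an effective divisor of degree at most $d$ on $X$, rational over $K_n$ but not over $K_{n-1}$. Then*
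$$R_\iota(\sigma D-D)=\alpha\,\Phi,\qquad\alpha\in\mathbb C_p^\times,\quad\Phi\in\mathbb T\otimes\mathcal O,\quad\Phi\equiv\operatorname{res}\lambda\bmod\varpi,$$
*where $\lambda$ is a non-zero polar part of order at most $\kappa d$, supported on the reductions of the divisors $\iota gD$.*

The bound $\kappa d$ depends neither on $n$ nor on $N$.

*Proof.* Since $p$ is unramified in $K$, we can form $\mathcal K=K_n\otimes_{K,\iota}W[1/p]$. It is a product of totally ramified extensions of $W[1/p]$, all of the same degree $e$. Let $w$ be the minimum of their normalized valuations, so that $w(p)=e$.

For large $n$, the element $\sigma$ lies in the inertia group. By Tate's computation [20, §3.1, Proposition 5], the different of the last step of the local tower has valuation $e+O(1)$. This valuation is also $(p-1)$ times that of $\sigma\pi-\pi$, for a uniformizer $\pi$. So there is a positive integer $C$, independent of $n$, such that
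$$w(\sigma a-a)\ge1+\frac{e-C}{p-1}\qquad\text{whenever }w(a)\ge0. \tag{2.2.1}$$
We take $n_0$ large enough that $e\ge2C$, and we put $\kappa=C+1$.

For $x\in X(\mathbf k)$, let $A_x\in\mathcal K[Z]$ be the polynomial $\prod_P(1-t_x(P)Z)$. Here, on each factor of $\mathcal K$, the product runs over the points of $D$ in the residue disc of $x$. This polynomial has degree at most $d$, and its non-constant coefficients satisfy $w\ge1$. Write
$$u_x=\frac{\sigma A_x-A_x}{A_x},\qquad-\log(1+u_x)=\sum_{k\ge1}z_{x,k}Z^k .$$
Then $z_{x,k}=(\sigma-1)\sum_Pt_x(P)^k/k$. The divisors $D$ and $\sigma D$ have the same reduction, so integration in the residue discs gives
$$\log(\sigma D-D)=\sum_{x,k}Y_{x,k}\,z_{x,k}\quad\text{in }\mathbb T\otimes\mathcal K. \tag{2.2.2}$$
Let $\nu$ be the minimum of $w$ on the coefficients of all the $\sigma A_x-A_x$. It is finite because $\sigma D\neq D$. By (2.2.1), $(p-1)(\nu-1)\ge e-C$.

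*Some $z_{x,k}$ satisfies $w(z_{x,k})\le\nu$.* Choose $x$ and a factor of $\mathcal K$ at which $\nu$ is attained. Since $u_x(0)=0$, the series $u_x$ maps the closed unit disc of $\mathbb C_p$ onto the disc $w\ge\nu$. The linear term of $\log(1+U)$ is $U$, so on the latter disc the logarithm takes a value with $w\le\nu$. Hence some coefficient of $\log(1+u_x)$ has $w\le\nu$.

*If $k>\kappa d$, then $w(z_{x,k})>\nu$.* Put $w^*(\sum a_kZ^k)=\inf_k(w(a_k)-k/d)$. We have $w^*(A_x^{-1})\ge0$, hence $w^*(u_x)\ge\nu-1$. Therefore
$$w^*(\log(1+u_x))\ge\min_{i\ge0}\big(p^i(\nu-1)-ie\big)\ge\nu-1-C.$$
For the last inequality, the passage from $i=0$ to $i=1$ loses at most $C$, and each later step gains at least $2(e-C)-e\ge0$. Thus $w(z_{x,k})\ge\nu-\kappa+k/d$. This proves the assertion, and shows also that $z_{x,k}\to0$.

By the normal basis theorem, $\mathcal K^0=(\sigma-1)\mathcal K$ is a line over $\mathcal O[1/p]$, with $\chi(\gamma)$ acting as $\gamma$. Its $\mathcal O$-submodules are therefore totally ordered. So one of the $z_{x,k}$, say $z_0$, generates the module that they span, and we can write $z_{x,k}=c_{x,k}z_0$ with $c_{x,k}\in\mathcal O$.

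The elements of $\mathcal K^0$ with $w>\nu$ form an $\mathcal O$-submodule. By the first assertion it does not contain $z_0$, so it is contained in $\varpi\mathcal Oz_0$. By the second assertion, $c_{x,k}\equiv0\bmod\varpi$ for $k>\kappa d$.

Finally, the map $\rho=\sum_g\chi(g)^{-1}\iota g:\mathcal K\to\mathbb C_p$ is non-zero and vanishes on the $\sigma$-invariants. Its restriction to $\mathcal K^0$ is thus $\mathcal O$-linear and injective. Applying $\rho$ to (2.2.2) gives the proposition, with $\alpha=\rho(z_0)$, $\Phi=\sum c_{x,k}Y_{x,k}$ and $\lambda=\sum\bar c_{x,k}t_x^{-k}$. □

## 3. Heegner points and primes split in $K$

In this section $N=\ell^k$, where $\ell\neq p$ splits in $K$ as $\mathfrak l\bar{\mathfrak l}$.

3.1. **A quadratic relation.** For $m$ prime to $\ell$, let $\mathcal H_m^+$ be the set of points $(E,E[\mathfrak l^k])$ of $X(\overline{\mathbb Q})$ with $\operatorname{End}E=O_m$. The identification with $O_m$ is made through the action on the Lie algebra. Define $\mathcal H_m^-$ in the same way with $\bar{\mathfrak l}$. The group $\operatorname{Gal}(K[m]/K)$ acts simply transitively on each of these sets. An automorphism of $\overline{\mathbb Q}$ that is non-trivial on $K$ exchanges them.

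Choose $b\in\{2,3,5\}$ different from $\ell$ and $p$; this ensures that $O_b^\times=\{\pm1\}$. Let $n'$ be minimal with $K_n\subset K[bp^{n'}]$. Increasing $n_0$, we may suppose that $n'\ge2$ for $n>n_0$. Choose $x\in\mathcal H^+_{bp^{n'}}$, and let $y$ be the sum of its conjugates over $K_n$.

The divisor $y$ is rational over $K_n$ but not over $K_{n-1}$. Since $K[bp^{n'-1}]\cap K_\infty\subset K_{n-1}$, fact (a) shows that $\deg y\le[K[bp^\infty]:K_\infty]$. So $\deg y$ is bounded by an integer $d_0$ depending only on $K$ and $p$.

Choose an automorphism $\varphi$ of $\overline{\mathbb Q}$ that is non-trivial on $K$. If $p$ is inert, we take $\varphi$ to be induced by a continuous automorphism of $\mathbb C_p$ that fixes $\mu_{p^\infty}$ and acts as Frobenius on $W$. Let $R_1$ and $R_2$ be the maps of 2.2 for the inclusion of $K_n$ and for $\varphi$. If $p$ is inert, then $R_2=\varphi R_1$.

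**3.1.1. Proposition.** *Put $\eta=\sigma y-y$. For every $\xi\in J(K_n)$,*
$$R_1(\xi)\,R_2(\eta)=R_2(\xi)\,R_1(\eta)\qquad\text{in }\mathbb T\otimes\mathbb C_p.$$

*Proof.* For each newform $f$ of level dividing $N$, put $U_f=\operatorname{Hom}_{\mathbb Q}(A_f,J)\otimes_{O_f}\mathbb C_p$. The $\chi$-component of $J(K_n)\otimes\mathbb C_p$ is $\bigoplus_fU_f\otimes V(f,\chi)$. After choosing bases of the lines $\operatorname{Lie}A_f\otimes_{O_f}\mathbb C_p$, we also have $\mathbb T\otimes\mathbb C_p=\bigoplus_fU_f$, and this is a decomposition into ideals.

The map $R_i$ factors through the $\chi$-component. By functoriality of the logarithm, it has the form $\bigoplus_f\mathrm{id}\otimes r_{i,f}$, where $r_{i,f}$ is a linear form on $V(f,\chi)$.

Fix $f$. If the component of $\eta$ in $U_f\otimes V(f,\chi)$ is zero, both sides have zero component in $U_f$. Otherwise Theorem 1.3.1 gives $\dim V(f,\chi)=1$. The theorem applies because a field of complex multiplication of $f$ would be ramified at $\ell$, whereas $K[bp^{n'}]$ is not. The components of $\xi$ and $\eta$ can then be written $u\otimes v$ and $u'\otimes v$. Both sides have component $r_{1,f}(v)\,r_{2,f}(v)\,uu'$. □

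3.2. **Independence modulo $p$.** For large $N$, Lemma A.1.1 lets us regard $\mathcal H^\pm=\mathcal H_b^\pm$ as disjoint subsets of $X(\mathbf k)$. Frobenius preserves each of them if $p$ is split, and exchanges them if $p$ is inert.

**3.2.1. Lemma.** *Let $h\ge1$, and suppose $N$ large in terms of $K$, $p$ and $h$. Let $\lambda^+$ and $\lambda^-$ be non-zero polar parts of order at most $h$, supported on $\mathcal H^+$ and $\mathcal H^-$ respectively. If $p$ is inert, suppose that they have the same order. Then the $2h$ elements $T_m\operatorname{res}\lambda^\pm$, for $1\le m\le h$, are linearly independent over $\mathbf k$.*

*Proof.* For $p\nmid m$, the operator $T_m$ comes from the correspondence
$$(E,C)\longmapsto\sum_{\#H=m,\ H\cap C=0}(E/H,\,(C+H)/H).$$
This correspondence acts on polar parts by pull-back and trace, compatibly with $\operatorname{res}$. On $\Omega/p\Omega$, the operator $T_p$ is the Cartier operator, as one sees on $q$-expansions. Its transpose is therefore induced by the pull-back $\mathrm{Fr}$ of polar parts under the Frobenius morphism, which multiplies orders by $p$. Moreover $T_{mp^i}\equiv T_mT_p^i\bmod p$.

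A linear relation with coefficients $c_m^\pm$ thus says that $\operatorname{res}\Lambda=0$, where
$$\Lambda=\sum_{p\nmid m}T_m\mu_m,\qquad\mu_m=\sum_{i\ge0}\big(c^+_{mp^i}\mathrm{Fr}^i\lambda^++c^-_{mp^i}\mathrm{Fr}^i\lambda^-\big).$$
By Serre duality, $\Lambda$ is the polar part of a rational function on $X_{\mathbf k}$. The degree of this function is bounded in terms of $K$, $p$ and $h$. But the gonality of $X_0(N)_{\mathbf k}$ tends to infinity with $N$ (Poonen [18]). Hence the function is constant, and $\Lambda=0$.

Next, $\mu_m$ vanishes only if all its coefficients do. If $p$ is split, the terms of opposite signs have disjoint supports, and the terms of the same sign have distinct orders. If $p$ is inert, take the largest $i$ that occurs. The two terms of index $i$ have disjoint supports, and their order exceeds that of all the other terms.

Suppose then that the relation is non-trivial. Let $m$ be maximal with $\mu_m\ne0$, and let $x_0=(E,C)\in\mathcal H^+\cup\mathcal H^-$ be a pole of $\mu_m$. Consider all the points occurring in $T_{m'}x'$, for $x'\in\mathcal H^+\cup\mathcal H^-$ and $m'\le h$ prime to $p$. A single order of $K$, of bounded conductor prime to $p$, acts on all these pairs. By Lemma A.1.1, their isomorphisms and automorphisms can be computed in characteristic zero.

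Write $E=\mathbb C/\mathfrak a$, and choose an invertible $O_{bm}$-ideal $\mathfrak a'$ with $\mathfrak a'O_b=\mathfrak a$. Then $H=m^{-1}\mathfrak a'/\mathfrak a$ is cyclic of order $m$. It meets $C$ trivially: if $\ell\mid m$, its subgroup of order $\ell$ is not stable under $O_b$. Let $x_1=(E/H,(C+H)/H)$.

We claim that $x_1$ occurs only once among the $T_{m'}x'$ with $m'\le m$. Indeed, the dual of an isogeny of degree $m'$ from $x'$ to $x_1$ corresponds to an $O_b$-lattice containing $\mathfrak a'$ with index $m'$. This lattice contains $\mathfrak a$, so $m'=m$ and the isogeny is $E\to E/H$. The level structure $C'$ of $x'$ then satisfies $C'+H=C+H$. If $C'\ne C$, then $C+C'=E[N]$, which is impossible for $N>m$.

Both $x_0$ and $x_1$ have automorphism group $\{\pm1\}$. The branch of the correspondence joining them is therefore a local isomorphism. Hence $\Lambda$ has a pole at $x_1$, a contradiction. □

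3.3. **Descent to a fixed layer.**

**3.3.1. Proposition.** *Let $d\ge1$, and suppose $N$ large in terms of $K$, $p$ and $d$. Let $D$ be an effective divisor of degree at most $d$ on $X_0(N)$, rational over $K_\infty$, whose points are close to $\infty$ at $p$. Then $D$ is rational over $K_{n_0}$.*

*Proof.* Let $K_n$ be the smallest layer over which $D$ is rational, and suppose $n>n_0$. Apply Proposition 2.2.1 to $D$ and to $y$. For $i=1,2$ we obtain
$$R_i(\sigma D-D)=\alpha_i\Phi_i,\qquad R_i(\eta)=\beta_i\Psi_i,\qquad\alpha_i,\beta_i\in\mathbb C_p^\times,$$
where, modulo $\varpi$,
$$\Phi_i\equiv\sum_{m\le\kappa d}c_{i,m}T_m,\qquad\Psi_i\equiv\operatorname{res}\lambda_i .$$
For each $i$, the $c_{i,m}\in\mathbf k$ are not all zero, and $\lambda_i$ is a non-zero polar part of order at most $\kappa d_0$.

A point of $\mathcal H^\pm_{bp^{n'}}$ is joined to a point of $\mathcal H^\pm$ by an isogeny of degree $p^{n'}$ respecting the level structures. In characteristic $p$, an isogeny of degree $p$ is a Frobenius or a Verschiebung, up to isomorphism. The reduction of $\mathcal H^\pm_{bp^{n'}}$ therefore lies in $\mathcal H^\pm$ if $p$ is split or $n'$ is even, and in $\mathcal H^\mp$ otherwise.

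Thus one of $\lambda_1,\lambda_2$ is supported on $\mathcal H^+$ and the other on $\mathcal H^-$. If $p$ is inert, we may take $\Psi_2=\varphi\Psi_1$ and $\lambda_2=\varphi\lambda_1$, so that the orders agree.

Proposition 3.1.1 gives $\alpha_1\beta_2\,\Phi_1\Psi_2=\alpha_2\beta_1\,\Phi_2\Psi_1$. Divide by whichever of the two scalars has the larger absolute value, and reduce. We find $(v_1,v_2)\ne(0,0)$ in $\mathbf k^2$ such that
$$v_1\sum_mc_{1,m}T_m\operatorname{res}\lambda_2=v_2\sum_mc_{2,m}T_m\operatorname{res}\lambda_1 .$$
This contradicts Lemma 3.2.1, applied with $h=\kappa\max(d,d_0)$. □

## 4. Gross points and primes not split in $K$

In this section $p$ is arbitrary, $c$ is prime to $p$, and $\ell\neq p$ is inert or ramified in $K$. We put $\Delta=\ell^{2j+1}$ with $j\ge\operatorname{ord}_\ell c$. This last condition is automatic once $\Delta$ is large.

4.1. Let $B\supset K$ be the quaternion algebra ramified at $\ell$ and $\infty$. Let $\mathfrak O$ be the maximal order of $B_\ell$ and $\mathfrak P$ its maximal ideal. For $r\ne\ell$, identify $B_r$ with $\operatorname{End}_{\mathbb Q_r}(K_r)$, compatibly with $K$, in such a way that a fixed maximal order containing $O_K$ becomes $\operatorname{End}(O_K\otimes\mathbb Z_r)$. Define an order $\mathcal R$ by
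$$\mathcal R_\ell=O_c\otimes\mathbb Z_\ell+\ell^j\mathfrak O,\qquad\mathcal R_r=\operatorname{End}(O_c\otimes\mathbb Z_r)\quad(r\ne\ell).$$
Then $\mathcal R\cap K=O_c$. Since $\mathfrak O/\mathfrak P$ is commutative, the commutators $uv-vu$ of $\mathcal R_\ell$ and of its conjugates lie in $\ell^j\mathfrak P$. Their reduced norms are therefore divisible by $\Delta$.

Put $\mathcal X=B^\times\backslash\hat B^\times/\hat{\mathcal R}^\times$ and $G_n=\operatorname{Pic}(O_{cp^n})$. Choose $g_n\in B_p^\times$ carrying $O_K\otimes\mathbb Z_p$ to $O_{p^n}\otimes\mathbb Z_p$. The Gross points [7] of conductor $cp^n$ are the points
$$x(\tau)=[\tau g_n]\in\mathcal X,\qquad\tau\in G_n .$$

**4.1.1. Lemma.** *Let $\alpha=cp^n\vartheta$, and suppose $\Delta>4\operatorname{Nrd}\alpha$. Let $t,\delta\in\hat K^\times$, and put $\hat{\mathcal R}'=tg_n\hat{\mathcal R}g_n^{-1}t^{-1}$. Then $B^\times\cap\delta\hat{\mathcal R}'^\times\subset K^\times$. In particular, $\tau\mapsto x(\tau)$ is injective on $G_n$.*

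*Proof.* Let $\gamma=\delta u$ belong to this intersection. We have $\alpha\in\hat{\mathcal R}'$ and
$$\gamma^{-1}\alpha\gamma-\alpha=u^{-1}(\alpha u-u\alpha).$$
The reduced norm of this element is an integer divisible by $\Delta$, and it is at most $4\operatorname{Nrd}\alpha$. So it is zero, and $\gamma\in K$.

An equality $x(t\delta)=x(t)$ provides such a $\gamma$. Then $\delta^{-1}\gamma\in\hat K^\times\cap\hat{\mathcal R}'^\times=\hat O_{cp^n}^\times$, so $\delta$ is trivial in $G_n$. □

4.2. **Coincidences between Gross points.** For fixed $\Delta$ the set $\mathcal X$ is finite, so injectivity fails when $n$ is large. A weaker property holds for all $n$.

**4.2.1. Proposition.** *Let $0<\epsilon<1$, and suppose $\Delta$ large in terms of $K$, $p$, $c$ and $\epsilon$. For every $n$ and every $\delta\ne1$ in $G_n$, at most $\epsilon\,\#G_n$ elements $\tau$ satisfy $x(\tau\delta)=x(\tau)$.*

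We need a standard estimate for polynomials. Let $\mu$ be the Haar probability measure on $\mathbb Z_p$.

**4.2.2. Lemma.** *Let $F(z)=a\max_i|P_i(z)|_p$, where $a>0$ and the $P_i\in\mathbb Q_p[z]$ are finitely many polynomials of degree at most 2. Let $F^*$ be the same expression formed with the Gauss norms of the $P_i$. If $0<A<A'<F^*$, then*
$$\mu\{F\le A\}\le2p\,(A/A')^{1/2}\,\mu\{F\le A'\}.$$

*Proof.* For a disc $U=z_0+p^k\mathbb Z_p$, define $F^*(U)$ using the Gauss norms of the $P_i(z_0+p^kz)$. This number bounds $F$ on $U$, and it grows by a factor at most $p^2$ on passing to the next larger disc.

The maximal discs with $F^*(U)\le A'$ are disjoint and cover $\{F\le A\}$. None of them is $\mathbb Z_p$, so each satisfies $F^*(U)>A'/p^2$.

Put $\theta=p(A/A')^{1/2}$; we may assume $\theta<1$. On such a disc, the condition $F\le A$ forces a fixed $P_i$ to be at most $\theta^2$ times its Gauss norm. After normalization, this polynomial is a product over $\mathbb C_p$ of two factors of degree at most 1 and Gauss norm 1. Each factor is at most $\theta$ on a set of relative measure at most $\theta$. Summing over the discs gives the lemma. □

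*Proof of Proposition 4.2.1.* By Lemma 4.1.1, we may assume that $m=n-1$ is larger than any fixed constant. It is enough to treat one coset of $\ker(G_n\to G_1)$. Represent this coset and $\delta$ by ideles $t$ and $\delta$ with trivial component at $p$.

As $z$ runs over $\mathbb Z_p$, the classes $\tau_z=t\,(1+pz\vartheta)$, with the second factor placed at $p$, cover the coset uniformly. With $e_1=1$ and $e_2=p\vartheta$, the corresponding lattices are
$$\Lambda_z=(1+pz\vartheta)(O_{p^n}\otimes\mathbb Z_p)=\mathbb Z_p(e_1+ze_2)+\mathbb Z_p\,p^me_2 .$$
If $\gamma\in B$ has matrix $(a_{ik})$ in the basis $(e_1,e_2)$, its matrix in this basis of $\Lambda_z$ is
$$\begin{pmatrix}a_{11}+a_{12}z&p^ma_{12}\\p^{-m}\big(a_{21}+(a_{22}-a_{11})z-a_{12}z^2\big)&a_{22}-a_{12}z\end{pmatrix}. \tag{4.2.1}$$
Let $\|\gamma\|_z$ be the largest $p$-adic absolute value of these entries. Let $\mathcal R_z\subset B$ be the order equal to $t\hat{\mathcal R}t^{-1}$ away from $p$ and to $\operatorname{End}\Lambda_z$ at $p$. Put $A=(4p/\epsilon)^2$. Call $z$ *bad* if $\mathcal R_z$ contains a non-scalar element of reduced norm at most $A^4$.

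*Step 1: the bad set has small measure.* The ring $\mathcal R_z[1/p]$ does not depend on $z$. For each $\mathbb Q$-line of elements of trace zero in $B$, choose a generator $\beta$ of its intersection with this ring, and put
$$F_\beta(z)=(\operatorname{Nrd}\beta)^{1/2}\,\|\beta\|_z .$$
Then $F_\beta(z)^2$ is the reduced norm of a generator of $\mathbb Q\beta\cap\mathcal R_z$. If $z$ is bad, with witness $\gamma$, the element $\gamma-\bar\gamma$ shows that $F_\beta(z)\le2A^2$ for some $\beta$.

Let $A'>2A^2$. If $\Delta>4A'^4$, the sets $\{F_\beta\le A'\}$ are disjoint. Indeed, two independent elements of $\mathcal R_z$ of trace zero and of norm at most $A'^2$ would have a non-zero commutator of norm at most $4A'^4$.

For the matrix $(a_{ik})$ of $\beta$ we have $(\operatorname{Nrd}\beta)^{1/2}\max|a_{ik}|_p\ge1$, because $\operatorname{Nrd}\beta\in\mathbb Z[1/p]$. Since $a_{22}=-a_{11}$, the lower left entry of (4.2.1) gives $F_\beta^*\ge p^m/2$. So Lemma 4.2.2 applies once $p^m>2A'$, and it yields
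$$\mu(\text{bad})\le2p\,(2A^2/A')^{1/2}.$$
We fix $A'$ so that the right side is at most $(2A^2+1)^{-4}$.

*Step 2: few elements are small at the same point.* Let $S$ be the set of $\gamma\in B^\times$ that lie in $\delta t\hat{\mathcal R}^\times t^{-1}$ away from $p$, taken modulo $\pm p^{\mathbb Z}$. Put
$$F_\gamma(z)=\|\gamma\|_z\,|\operatorname{Nrd}\gamma|_p^{-1/2}.$$
Then $F_\gamma(z)\ge1$, with equality exactly when $\gamma\Lambda_z$ is homothetic to $\Lambda_z$. If $x(\tau_z\delta)=x(\tau_z)$, then $F_\gamma(z)=1$ for some $\gamma\in S$.

Suppose that $F_\gamma(z)\le A$ and $F_{\gamma'}(z)\le A$. After multiplication by a power of $p$, the element $\gamma^{-1}\gamma'$ lies in $\mathcal R_z$ and has norm at most $A^4$. It is scalar only if $\gamma=\gamma'$ in $S$.

Hence at most one $\gamma$ satisfies $F_\gamma(z)\le A$ when $z$ is not bad. For any $z$ there are at most $(2A^2+1)^4$ of them, since distinct points of $\mathcal R_z$ are at distance at least 1 in $B\otimes\mathbb R$. By Step 1,
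$$\sum_{\gamma\in S}\mu\{F_\gamma\le A\}\le2 .$$

*Step 3: conclusion.* By Lemma 4.2.2, the elements $\gamma$ with $F^*_\gamma>A$ account for a set of coincidences of measure at most $4pA^{-1/2}=\epsilon$.

Suppose instead that $F_\gamma^*\le A$. As $p^m>A$, formula (4.2.1) shows that $a_{12}$, $a_{21}$ and $a_{22}-a_{11}$ have absolute value less than $|\operatorname{Nrd}\gamma|_p^{1/2}$. So $\gamma$, multiplied by a power of $p$, is an automorphism of $\mathbb Z_pe_1+\mathbb Z_pe_2=O_p\otimes\mathbb Z_p$. Lemma 4.1.1, with $n=1$, gives $\gamma\in K$. If $F_\gamma(z)=1$ for some $z$, it follows that $\delta\in K^\times\hat O_{cp^n}^\times$, contrary to the hypothesis. These elements therefore contribute no coincidence. □

4.3. **Non-vanishing of $L$-functions.**

**4.3.1. Proposition.** *Suppose $\Delta$ large in terms of $K$, $p$ and $c$. For every character $\chi$ of finite order of $\operatorname{Gal}(K[cp^\infty]/K)$, there is a newform $f$ of weight 2, trivial character and level dividing $\Delta$, such that $L(f/K,\chi,1)\neq0$ and $f$ has no complex multiplication by a subfield of $K[cp^\infty]$.*

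*Proof.* Let $n$ be minimal such that $\chi$ factors through $G_n$. We first show that the divisor $\Theta=\sum_{\tau\in G_n}\chi(\tau)x(\tau)$ on $\mathcal X$ is non-zero.

For $n\ge3$ the kernel of $G_n\to G_2$ is cyclic, and $\chi$ is injective on it by minimality of $n$. So $\#\ker\chi\le\#G_2$ in all cases. Put $M=4p\,\#G_1$ and $G'=\chi^{-1}(\mu_M)$, so that $\#G'\le M\,\#G_2$.

The values of $\chi$ lie in $\mu_{Mp^\infty}$, and those outside $\mu_M$ have trace zero to $\mathbb Q(\mu_M)$. If $\Theta=0$, the trace of $\chi(\tau)^{-1}\Theta$ gives
$$\sum_{\delta\in G'}\chi(\delta)\,x(\tau\delta)=0\qquad\text{for every }\tau\in G_n.$$
Each $\tau$ then satisfies $x(\tau\delta)=x(\tau)$ for some $\delta\ne1$ in $G'$. This contradicts Proposition 4.2.1 with $\epsilon=(M\,\#G_2)^{-1}$.

The functions on $\mathcal X$ that factor through the reduced norm are spanned by at most four characters of order at most 2. We claim that $\Theta$ does not vanish on their orthogonal complement. If $\chi^2\neq1$, this holds because $\Theta$ vanishes on those characters.

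If $\chi^2=1$, the support of $\Theta$ has at most $2\,\#G_2$ elements. But the support of a non-zero divisor that vanishes on the orthogonal complement contains a whole fibre of the norm. The fibres have equal mass, and the total mass $(\ell-1)[\mathfrak O^\times:\mathcal R_\ell^\times]/12$ tends to infinity with $\Delta$. This proves the claim.

There is thus an infinite-dimensional automorphic representation of $B^\times$, trivial at infinity, with an $\hat{\mathcal R}^\times$-fixed vector $\phi$ such that $\sum_\tau\chi(\tau)\phi(\tau g_n)\neq0$. By Jacquet–Langlands it corresponds to a newform $f$ of weight 2 and trivial character. Its component at $\ell$ is trivial on $\mathfrak O^\times\cap(1+\mathfrak P^{2j})$, so the level of $f$ divides $\ell^{2j+1}$. By Waldspurger's theorem [22], the non-vanishing of this toric period implies $L(f/K,\chi,1)\ne0$.

It remains to control complex multiplication. If $f$ has complex multiplication by $K'$, then $\ell$ is the only prime ramified in $K'$. When $\ell\nmid cD_K$, the field $K'$ is therefore not contained in $K[cp^\infty]$.

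When $\ell\mid cD_K$, fix a prime $r\neq p$ with $r\equiv-1\bmod 8cD_K$, and carry out the argument above with $cr$ in place of $c$. The prime $r$ is inert in $K$, so $(O_K\otimes\mathbb Z_r)^\times$ permutes transitively the sublattices of index $r$ of $O_K\otimes\mathbb Z_r$. As $\chi$ is trivial on this group, the period of $\phi$ is a multiple of the Hecke eigenvalue $a_r(f)$. Hence $a_r(f)\neq0$. Since $r$ would be inert in $K'$, the form $f$ has no complex multiplication. □

4.4. **Points close to the cusp.**

**4.4.1. Proposition.** *Let $\Delta$ be as in Proposition 4.3.1. Let $s$ be an odd prime, inert in $K$ and prime to $cp\ell\,\#G_1$. The only point of $X_0(\Delta)(K[cp^\infty])$ that is close to $\infty$ at $s$ is $\infty$.*

*Proof.* Let $P\ne\infty$ be such a point, defined over $K[cp^n]$. Embed $\overline{\mathbb Q}$ in $\mathbb C_s$, and let $q_g$ be the parameter of $gP$, for $g\in G_n$. By fact (c), the $q_g$ lie in an unramified extension of $\mathbb Q_s$. So $a=\min_g\operatorname{ord}_sq_g$ is a positive integer.

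Let $\chi$ be a character of $G_n$, and let $f$ be given by Proposition 4.3.1. By Theorem 1.3.1, $V(f,\chi)=0$. The $\chi$-resolvent of the logarithm attached to $f\,dq/q$ therefore vanishes on $P-\infty$:
$$\sum_{g\in G_n}\chi(g)^{-1}\sum_{m\ge1}\frac{a_m(f)}m\,q_g^m=0 .$$
Since $s$ is odd, the terms with $m\ge2$ are divisible by $s^{a+1}$. Since $a_1(f)=1$, we get
$$\sum_{g\in G_n}\chi(g)^{-1}q_g\equiv0\bmod s^{a+1}.$$
This congruence no longer involves $f$, and it holds for every $\chi$. The order of $G_n$ is prime to $s$, so Fourier inversion gives $q_g\equiv0\bmod s^{a+1}$ for all $g$. This contradicts the definition of $a$. □

## 5. Uniform bounds for the torsion

5.1. Sections 3 and 4 cover complementary sets of primes.

**5.1.1. Theorem.** *Let $K$ be an imaginary quadratic field, $p$ a prime, and $c$ a positive integer prime to $p$.*

*1) There is a constant $B_1(K,p,c)$ with the following property. If $\ell\neq p$ is not split in $K$, and an elliptic curve over $K[cp^\infty]$ has a rational point of order $\ell^k$, then $\ell^k\le B_1$.*

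*2) Suppose $p$ unramified in $K$. For every $d\geq1$ there is a constant $B_2(K,p,d)$ with the following property. If $\ell\ne p$ is split in $K$, and an elliptic curve over an extension of $K_\infty$ of degree at most $d$ has a rational point of order $\ell^k$, then $\ell^k\le B_2$.*

*3) Suppose $p$ unramified in $K$. There is a constant $B(K,p,c)$ such that, for every elliptic curve $E$ over $K[cp^\infty]$, the prime-to-$p$ part of $E(K[cp^\infty])_{\rm tors}$ has order at most $B$. In particular, only finitely many primes occur as the order of a rational point of an elliptic curve over $K[cp^\infty]$, or over its subfield $K_\infty$.*

*Proof.* 1) Fix two odd primes that are inert in $K$ and prime to $cp\,\#G_1$. One of them, say $s$, differs from $\ell$. By fact (c), the residue fields of $K[cp^\infty]$ above $s$ have $s^2$ elements.

If $\ell^k$ is large, Lemma 1.2.1 gives a non-cuspidal point of $X_0(N)(K[cp^\infty])$ close to $\infty$ at $s$, where $N\ge\ell^k/(1+s)^2$ is a power of $\ell$. Let $\Delta$ be the largest odd power of $\ell$ dividing $N$, so that $\Delta\ge\sqrt N$. The image of this point in $X_0(\Delta)$ contradicts Proposition 4.4.1.

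2) Let $F$ be the extension of $K_\infty$. By fact (b), the sizes of its residue fields above $p$ are bounded in terms of $K$, $p$ and $d$. If $\ell^k$ is large, Lemma 1.2.1 with $r=p$ gives points $P_1\in X_1(N)(F)$ and $P\in X_0(N)(F)$, with $\ell^k/N$ bounded.

Apply Proposition 3.3.1 to the sum of the conjugates of $P$ over $K_\infty$. This divisor is rational over $K_{n_0}$, so $[K(P):K]\le dp^{n_0}$. By part 2) of Lemma 1.2.1, the local degrees of $K(P_1)$ above $p$ are then bounded.

Write $K(P_1)\cap K_\infty=K_m$. Fact (b) shows that $m$ is bounded. Moreover
$$[K(P_1):K_m]=[K_\infty(P_1):K_\infty]\le d.$$
So $P_1$ is a non-cuspidal point of bounded degree on $X_1(N)$, and Merel's theorem [14] bounds $N$.

3) Apply 1), and apply 2) with $d=[K[cp^\infty]:K_\infty]$. Together they bound every prime power prime to $p$ that occurs as the order of a rational point. The prime-to-$p$ torsion therefore has bounded exponent, hence bounded order. □

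**Remarks.** 1) The analogue for isogenies is false. For every prime $\ell\nmid cp$ split in $K$, the Heegner points give infinitely many points of $X_0(\ell)$ over $K[cp^\infty]$.

2) Three cases are not settled here: points of $p$-power order, split primes $\ell$ when $p$ ramifies in $K$, and non-split primes $\ell$ over an arbitrary finite extension of $K_\infty$.

## Appendix A

**A.1. Reduction of points with complex multiplication.** The following lemma was used in §3. Its proof is a classical commutator argument (see for instance Kaneko [9]), as is that of Lemma 4.1.1.

**A.1.1. Lemma.** *Let $O$ be an order of $K$ whose discriminant $\mathfrak d$ is prime to $p$. Let $E$ and $E'$ be elliptic curves over $\overline{\mathbb Q}$, with actions of $O$ that induce the inclusion $O\subset\overline{\mathbb Q}$ on their Lie algebras. Let $C$ and $C'$ be $O$-stable cyclic subgroups of order $N$, where $N>\mathfrak d^2$ is prime to $p$. Then every isomorphism between the reductions of $(E,C)$ and $(E',C')$ over $\mathbf k$ lifts to $\overline{\mathbb Q}$.*

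*Proof.* Write $O=\mathbb Z[\alpha]$, with $\alpha$ of norm at most $(|\mathfrak d|+1)/4$. The isomorphism transports the action of $\alpha$ on $\bar E'$ to an endomorphism $\alpha'$ of $\bar E$.

Both $\alpha$ and $\alpha'$ act by scalars on $C$. Their commutator thus kills $C$ and has degree at most $\mathfrak d^2<N$, so it is zero. Hence $\alpha'$ is $\alpha$ or $\bar\alpha$. Now $\alpha$ and $\alpha'$ agree on $\operatorname{Lie}\bar E$, whereas $\alpha-\bar\alpha$ is a unit at $p$. So $\alpha'=\alpha$, and the isomorphism is $O$-linear.

The spaces $\operatorname{Hom}_O(E,E')\otimes\mathbb Q$ and $\operatorname{Hom}_O(\bar E,\bar E')\otimes\mathbb Q$ are both lines over $K$. The isomorphism therefore lifts to an $O$-linear quasi-isogeny $u$ of degree 1. It is an isomorphism on the Tate modules at all primes other than $p$.

If $p$ is inert, $u$ acts on the $p$-adic Tate modules through an element of $K_p$ of unit norm, which is a unit. If $p$ is split, the $p$-adic Tate module is the sum of two $O$-stable summands of rank one, and one of them is the Tate module of the reduction. The map $u$ is an isomorphism on that summand, and on the other because its degree is 1. In both cases $u$ is an isomorphism. □
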